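\documentclass[10pt]{amsart}
\usepackage{amssymb,tikz-cd}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\bs}{\mathbf s}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bR}{\mathbf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Hyp}{\mathbb H}
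\newcommand{\orb}{\mathrm{orb}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CBM}{C^{\mathrm{BM}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Mirror symmetry and $K$-theory]{Mirror symmetry and $K$-theory for Langlands dual character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the topological mirror symmetry predicted by Hausel--Thaddeus, in Hausel's mixed Hodge form, for every semisimple group $G$ and generic regular semisimple boundary monodromy: the character varieties of $G$ and $G^\vee$ have the same orbifold cohomology, with the same weights.

We then identify the orbifold cohomology for $G$ with the algebraic $K$-theory for $G^\vee$. This is a global counterpart of Eberhardt's $K$-theoretic Koszul duality for flag varieties.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
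\tableofcontents

\section{Introduction}
Let $G\supset B\supset T$ be a semisimple group of rank $n$ with a Borel subgroup and a maximal torus, and let $G^\vee$ be its Langlands dual. Let $\Sigma$ be a compact oriented surface of genus $g$ with $k\geq1$ boundary circles, where $2g-2+k>0$. For $t\in T^k$, let $M_G$ be the stack of $G$-local systems on $\Sigma$ whose $j$-th boundary monodromy is conjugate to $t_j$. If $t$ is \emph{generic} (Definition \ref{def:generic}), this is a smooth Deligne--Mumford stack of dimension
$$d=(2g-2)\dim G+k(\dim G-n).$$
Define $M_{G^\vee}$ using any generic tuple in the dual torus. We write $H^{i,r}_\orb$ for the part of weight $2r$ in the $i$-th orbifold cohomology group. Odd weights do not occur.

\begin{theorem*}
(1) Over $\mathbb C$, and over $\Fp$ for large $p$, there are isomorphisms
$$H^{i,r}_\orb(M_G)\cong H^{i,r}_\orb(M_{G^\vee}).$$
(2) Over $\Fp$ for large $p$, there is a commutative diagram
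\begin{center}
\begin{tikzcd}
H^{i,r}_\orb(M_G)\arrow{r}{\sim}\arrow[hook]{d}& H^{i+d-2r,\,d-r}_\orb(M_{G^\vee})\arrow[hook]{d}\\
H^i_\orb(M_G)\arrow{r}{\sim}& K_{d-i}(M_{G^\vee})\otimes\Ql
\end{tikzcd}
\end{center}
whose bottom row is the direct sum of the top rows over all $r$.
\end{theorem*}

The diagram is modelled on the main result of Eberhardt \cite{Ebe}. The Koszul duality of Beilinson--Ginzburg--Soergel \cite{Soe,BGS} relates mixed sheaves on Langlands dual flag varieties and trades the twist $(1)$ for the twist $(1)[2]$. Eberhardt forgets these two twists and obtains an equivalence between constructible sheaves for $G$ and $K$-motives for $G^\vee$; see \cite{EE} for a monoidal version. Our theorem shows that the same pattern holds on surfaces.

Part (1) is \emph{topological mirror symmetry}. Hausel--Thaddeus \cite{HT1,HT2} conjectured it for moduli of Higgs bundles for $\mathrm{SL}_N$ and $\mathrm{PGL}_N$, and expected it for all dual pairs. Hausel \cite{Hau} proposed the version for character varieties and their mixed Hodge polynomials. The Higgs version in type $A$ was proved by Groechenig--Wyss--Ziegler \cite{GWZ1} and again by Maulik--Shen \cite{MS}. For parabolic Higgs bundles see \cite{GO,She} in type $A$ and \cite{WWW} in types $B$ and $C$. For general $G$ there are the results of Ng\^o \cite{Ngo} and Groechenig--Wyss--Ziegler \cite{GWZ2} over the anisotropic part of the Hitchin base. Higgs bundles see the weight filtration only through a $P=W$ theorem; for reductive groups see the recent preprint \cite{Su}. We use neither Higgs bundles nor $P=W$. For general $G$ we know of no earlier proof of (1), even for Betti numbers.

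We prove a finer statement. Orbifold cohomology is a sum over sectors $M_G^\bs$, indexed by $\bs\in T^k$. Moving $t$ splits the cohomology of each sector into generalised monodromy eigenspaces, indexed by $\bk\in(T^\vee)^k$. Theorem \ref{thm:mirror} says that, up to an explicit shift,
$$H^*(M_G^\bs)_{\bk}\cong H^*(M_{G^\vee}^{\bk})_\bs.$$
An exchange of this shape appears for point counts of Hitchin fibres in \cite{GWZ2}.

The proof has two steps. First we let $t$ vary over all of $T^k$, including the non-generic values. The homology of the total space can be computed in a Hecke category. As in the construction of Koszul duality, purity and Soergel's Erweiterungssatz turn this into a formula in Soergel bimodules, and the formula is symmetric in $G$ and $G^\vee$. The idea that Hecke categories compute the homology of character stacks, and that this should lead to Langlands duality, is due to Ben-Zvi--Nadler and Ben-Zvi--Gunningham--Nadler \cite{BN,BGN}.

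The Hecke category cannot tell one value of $t$ from another. The second step, which is the main new point, recovers the generic fibre nevertheless. With suitable coefficients, the homology of the total space is a module over a polynomial ring, and \emph{the cohomology of the generic fibre is its largest finite dimensional quotient}.

Section 2 recalls graded sheaves and monodromic Hecke categories. Section 3 shows how to recover the generic fibre. Section 4 gives the formula in Soergel bimodules and proves the Theorem. The appendix extends Mellit's curious hard Lefschetz theorem to our sectors, which is needed only for (2).

\begin{remark}
(1) Our isomorphisms depend on choices, such as an invariant form.\\\noindent
(2) We do not treat closed surfaces, non-regular monodromy or integral coefficients.
\end{remark}

\section{Monodromic Hecke categories d'apr\`es Lusztig--Yun}
Unless stated otherwise we work over $\Fp$ with $p$ large, and with coefficients in $\Ql$. We write $U$ for the unipotent radical of $B$ and $W$ for the Weyl group. We fix a positive definite $W$-invariant form on $\ft=X_*(T)\otimes\mathbb Q$.

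\subsection{Graded sheaves and purity}
We need mixed sheaves on stacks and use the graded sheaves of Ho--Li \cite{HL}. Let $\Vc$ be the derived $\infty$-category of vector spaces graded by \emph{weight}. For a stack $X$ of finite type with affine stabilisers, let $\D(X)$ be the ind-completion of the category of constructible graded sheaves. These categories are $\Vc$-linear, have six functors and are generated by the simple perverse sheaves. For mixed $\ell$-adic complexes, the object $\Hom(F,F')\in\Vc$ computes the geometric Ext groups, graded by Frobenius weight. We put
$$\langle1\rangle=(1/2)[1],\qquad C(X)=\Hom(\Ql,\Ql),\qquad \CBM(X)=\Hom(\Ql,\omega_X).$$
An object of $\Vc$ is \emph{pure} if its part of weight $i$ lies in cohomological degree $i$ for all $i$. Tensor products are derived.

\begin{lemma}\label{lem:formal}
Let $R_1\to R_2$ be a map of pure commutative algebras in $\Vc$, let $A$ be a pure $R_1$-algebra and let $P$ be a pure $A\otimes_{R_1}R_2$-module. Then these data are determined up to equivalence by their cohomology.
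\end{lemma}
\begin{proof}
The pure objects form the heart of a $t$-structure on $\Vc$ compatible with the tensor product. This heart is an ordinary symmetric monoidal category, which settles the claim for $R_1,R_2$ and $A$. The algebra $A\otimes_{R_1}R_2$ is connective for this $t$-structure. So its modules in the heart are the modules over the underived tensor product.
\end{proof}

\subsection{The Hecke stack of level $m$}
Fix $m$ prime to $p$. For $s\in T[m]$ let $G_s,B_s,U_s$ be the centralisers of $s$, and put $N_s=\dim U_s$. The group $G_s$ may be disconnected, and $B_s$ is a Borel subgroup of $G_s^\circ$. Let $\widetilde T\to T$ be the $m$-th power map of $T$ and let $\widetilde B_s=B_s\times_T\widetilde T$. Define
$$\bG=\coprod_{s\in T[m]/W}\mathrm{pt}/G_s,\qquad \bB=\coprod_{s\in T[m]}\mathrm{pt}/\widetilde B_s,\qquad \bH=\bB\times_\bG\bB.$$
Thus $\bG$ classifies $G$-bundles with an automorphism of order dividing $m$, and $\bH$ is the union of the stacks $\widetilde B_s\backslash\{h\in G\mid hs'h^{-1}=s\}/\widetilde B_{s'}$.

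The category $\D(\bH)$ has a convolution $*$, given by $*$-pullback to $\bB\times_\bG\bB\times_\bG\bB$ and proper pushforward. The unit $\one$ is the direct image of $\Ql$ along the diagonal of $\bB$. The ring $R=C(\mathrm{pt}/\widetilde T)$ acts on the left and on the right.

A \emph{label} is a pair $\fa=(s,\kappa)$ of an element and a character of $T[m]$. After choosing primitive $m$-th roots of unity, the set of labels is
$$\mathfrak A=X_*(T)/m\times X^*(T)/m.$$
Let $\Phi_\fa$ be the set of roots $\alpha$ with $\alpha(s)=1$ and $\kappa\circ\alpha^\vee=1$, and let $W_\fa$ be its Weyl group. Exchanging $s$ and $\kappa$ identifies the labels of $G$ with those of $G^\vee$. This respects the action of $W$ and the Coxeter groups $W_\fa$. So does inverting $s$ or $\kappa$, so that sign conventions for labels will play no role.

The two actions of $T[m]$ give a decomposition $\D(\bH)=\bigoplus\D_{\fa,\fb}$. The simple objects $\IC_w$ of $\D_{\fa,\fb}$ are indexed by the $w\in W$ with $w\fb=\fa$. We normalise them to be perverse of weight zero on the flag variety. The cosets $W_\fa w$ are called \emph{blocks}. Each block has a unique \emph{minimal} element $w$, characterised by $w\Phi_\fb^+=\Phi_\fa^+$. Let $\Pc$ be the category of finite sums of objects $\IC_w\langle i\rangle$. It is stable under convolution by the decomposition theorem.

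\begin{theorem}[Lusztig--Yun]\label{thm:LY}
(1) $\Hom(\IC_v,\IC_w)$ is pure. It vanishes unless $v$ and $w$ lie in the same block.\\\noindent
(2) If $w$ is minimal, then $\theta_w=\IC_w$ is invertible, $\theta_w*\IC_v\cong\IC_{wv}$ and $\IC_v*\theta_w\cong\IC_{vw}$. The right action of $f\in R$ on $\theta_w$ is the left action of $w(f)$.\\\noindent
(3) There is an $R$-bilinear monoidal equivalence $\Hyp_\fa$ from the part of $\Pc\cap\D_{\fa,\fa}$ in the block $W_\fa$ to the category of Soergel bimodules for $W_\fa$ acting on $R$.
\end{theorem}
\begin{proof}
For sheaves supported on the connected group $G_s^\circ$ this is proved in \cite[Sections 3--9]{LY}. Every component of $\{h\mid hs'h^{-1}=s\}$ contains some $\dot w\in N(T)$ with $\dot wB_{s'}\dot w^{-1}=B_s$. Its orbit is closed, and convolution with $\IC_w$ is translation by $\dot w$. This reduces the general case to the connected one.
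\end{proof}

\subsection{Erweiterungssatz}
Put $\bR=\prod_{\fa\in\mathfrak A}R$. Let $R_w$ denote $R$ with the right action twisted by $w$.

\begin{proposition}\label{prop:erw}
There is an $R$-bilinear fully faithful functor $\Hyp$ from $\Pc$ to graded $\bR$-bimodules, with $\Hyp(\one)=\bR$ and a natural isomorphism
$$\Hyp(F*F')\cong\Hyp(F)\otimes_\bR\Hyp(F').$$
Its essential image is the same for $G$ and $G^\vee$, if we exchange $s$ with $\kappa$ and identify the two rings $R$ by the invariant form.
\end{proposition}
\begin{proof}
An object in the block with minimal element $w$ has the form $F_0*\theta_w$, with $F_0$ in the block $W_\fa$. We send it to $\Hyp_\fa(F_0)\otimes_RR_w$, placed in position $(\fa,\fb)$. This is fully faithful on each block. There are no maps between the bimodules of different blocks, because they are free over $R$ and are generically sums of $R_v$ for disjoint sets of $v$. The image depends only on the action of $W$ on $\mathfrak A$ and $R$ and on the Coxeter groups $W_\fa$.

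Since $\theta_w*\theta_{w'}\cong\theta_{ww'}$, it remains to give a natural isomorphism
$$\Hyp_\fa(\theta_w*F_0*\theta_w^{-1})\cong R_w\otimes_R\Hyp_\fb(F_0)\otimes_RR_{w^{-1}}.$$
Let $\Theta_\fa$ be the simple object of the longest element of $W_\fa$, shifted so that $\Hyp_\fa(\Theta_\fa)=R\otimes_{R^{W_\fa}}R$. Full faithfulness gives $\Hyp_\fa\cong\Hom(\Theta_\fa,-)$. Conjugation by $\theta_w$ is an equivalence which takes $\Theta_\fb$ to $\Theta_\fa$ and twists both actions of $R$ by $w$. This gives the isomorphism.
\end{proof}
We do not claim, and will not need, any compatibility with associativity constraints.

\section{Character varieties in families}
\subsection{The family}
Let $\Mc$ be the stack of $G$-local systems on $\Sigma$ with a reduction to $B$ along the boundary. The boundary monodromies give a map $\chi:\Mc\to T^k$. Explicitly, let $Y$ be the variety of tuples $a_i,b_i,c_j\in G$ and $\xi_j\in G/U$ such that
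$$c_1\prod_{i=1}^g[a_i,b_i]\prod_{j=2}^kc_j=1,\qquad \xi_1=U,\qquad c_j\xi_j=\xi_jt_j\ \text{ for some }t_j\in T.$$
Then $\Mc=Y/(B\times T^{k-1})$ and $\chi=(t_1,\dots,t_k)$. An element $u\in T^k$ conjugates $a_i,b_i,c_j$ by $u_1$ and sends $\xi_j$ to $u_1\xi_ju_j^{-1}$.

For a Levi subgroup $L\supset T$ and $w\in W^k$ with $w_1=1$, consider the subtori
$$S_{L,w}=\Big\{t\in T^k\ \Big|\ \prod_jw_j(t_j)\in[L,L]\Big\},\qquad Z_{L,w}=\{(w_j^{-1}u)_j\mid u\in Z(L)^\circ\}.$$
Their cocharacter spaces are orthogonal complements in $\ft^k$. Either of them determines $L$ and the cosets $W_Lw_j$. A point of $Y$ is fixed by $Z_{L,w}$ if and only if $a_i,b_i,c_j\in L$ and $\xi_j\in L\dot w_jU/U$. Projecting the relation to $L/[L,L]$ shows that $\chi$ maps such points into $S_{L,w}$.

\begin{definition}\label{def:generic}
A tuple $t\in T^k$ is \emph{generic} if every $t_j$ has centraliser $T$ and $t$ lies in no $S_{L,w}$ with $L\neq G$.
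\end{definition}
For generic $t$ we have $M_G=\chi^{-1}(t)$. Its automorphism groups embed into $T$. They are finite, since otherwise the local system would reduce to a proper Levi subgroup. By the usual deformation theory, $M_G$ is smooth and symplectic of dimension $d$.

For $\bs\in T[m]^k$ let $\Mc^\bs=Y^\bs/(B_{s_1}\times T^{k-1})$, and let $M_G^\bs$ be its fibre over $t$. For sufficiently divisible $m$, the inertia stack of $M_G$ is $\coprod_\bs M_G^\bs$. Put $e=2g+k-1$. The sector $M_G^\bs$ is a character stack for $G_{s_1}$, smooth of dimension
$$d_\bs=(e-1)\dim G_{s_1}-kn.$$
The age of a symplectic automorphism is half the codimension of its fixed space. Hence the orbifold cohomology is
\begin{equation}\label{eq:orb}
H^*_\orb(M_G)=\bigoplus_\bs H^*(M_G^\bs)\langle d_\bs-d\rangle.
\end{equation}

\subsection{Cells}
The following decomposition adapts those of Deodhar \cite{Deo} and Mellit \cite{Mel}. We have to keep track of the non-generic fibres as well.

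By an \emph{affine fibration} we mean a composite of torsors under vector bundles, and we call it equivariant if every stage is. An equivariant affine fibration restricts to one on the fixed loci of a subtorus or of an element $\bs$. For a parabolic subgroup $P\supset B$, let $Y_P\subset Y$ be the closed subset where all $a_i,b_i,c_j$ lie in $P$.

\begin{proposition}\label{prop:cells}
There is a filtration of $Y$ by closed $T^k$-stable subsets whose successive differences $Y_\pi$, called \emph{cells}, have the following properties.
\begin{enumerate}
\item There is an equivariant affine fibration $Y_\pi\to D_\pi$, where $D_\pi$ is a coset of a closed subgroup of a torus. The group $T^k$ acts on $D_\pi$ by translations, say with kernel $Z_\pi$. The map $\chi$ factors through a translate of a homomorphism $D_\pi\to T^k$.
\item For some $(L,w)$ we have $\chi(Y_\pi)=S_{L,w}$ and $Z_\pi^\circ=Z_{L,w}$.
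\item If $P\supset B$ has Levi factor $L\supset T$, then $Y_P$ is a union of cells. It contains every cell whose image is of the form $S_{L,w}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The polygon.} Write $\xi_j=h_jU$ and $c_j=h_j\beta_jh_j^{-1}$, with $h_1=1$. View the letters of the word
$$\beta_1\prod_ia_ib_ia_i^{-1}b_i^{-1}\prod_{j\geq2}h_j\beta_jh_j^{-1}$$
as the sides of a polygon. To each corner attach the partial product of the word up to that corner, and its image $\eta\in G/U$. Each of the $e$ letters $x\in\{a_i,b_i,h_j\}$ labels two sides. There is a unique $\gamma_x\in G$ which carries the partial products at the ends of one side to those at the corresponding ends of the other. The $\eta$ and the $\gamma_x$ do not depend on the choice of the $h_j$.

Gluing paired sides links the corners into $k$ chains without cycles, and the $j$-th chain joins the two ends of $\beta_j$. Starting from $1$, the $\gamma_x$ therefore determine the partial products along the first chain, and so they determine $a_i,b_i,c_j$. The $\xi_j$ are then read off from the $\eta$. This identifies $Y$ with the variety of all $(\eta,\gamma)$ such that $\eta=U$ at the initial corner, the ends of $\beta_j$ differ by some $t_j\in T$, and each $\gamma_x$ matches the flags on its two sides.

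\emph{The cells.} The position of $h'U$ relative to $hU$ is the element $y\in N(T)$ with $h^{-1}h'\in UyU$. Fix the Bruhat cell $\bar x\in W$ of each $x$, and a reduced expression for it. The position along the side $x$ is then $\tau_x\dot\sigma_1\cdots\dot\sigma_l$ with $\tau_x\in T$. Given the flags, the choices of $\gamma_x$ form a torsor under a conjugate of $U\cap\bar xU\bar x^{-1}$. So forgetting the $\gamma_x$ is an affine fibration.

Insert the unique intermediate flags along each side. We obtain a closed walk $(\eta_\nu)$ in $G/U$ whose steps have positions $t_j$, $\tau_x^{\pm1}$ or $\dot\sigma^{\pm1}$. Let $y_\nu$ be the position of $\eta_\nu$ relative to $U$, and $v_\nu\in W$ its class. A cell is given by fixing all $\bar x$ and all $v_\nu$. Since we have successively refined by preimages of Bruhat stratifications, the cells can be ordered to form a filtration.

Consider a simple step $\dot\sigma^{\pm1}$, with simple root $\alpha_\nu$ and root subgroup $\epsilon$. If $\eta_\nu=hy_\nu U$ with $h\in U$, then $\eta_{\nu+1}=hy_\nu\epsilon(z_\nu)\dot\sigma^{\pm1}U$ for some $z_\nu\in\mathbb A^1$. A computation in $\mathrm{SL}_2$ leaves three cases.
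\begin{itemize}
\item \emph{Up:} $v_\nu\alpha_\nu>0$. Then $z_\nu$ is free and $y_{\nu+1}=y_\nu\dot\sigma^{\pm1}$.
\item \emph{Down:} $v_\nu\alpha_\nu<0$ and $z_\nu=0$. Again $y_{\nu+1}=y_\nu\dot\sigma^{\pm1}$.
\item \emph{Stay:} $v_\nu\alpha_\nu<0$ and $z_\nu\neq0$. Then $z_\nu$ does not depend on $h$, and $y_{\nu+1}=y_\nu\alpha_\nu^\vee(\pm z_\nu)$.
\end{itemize}
Let $w_j,v_x,v_x'$ be the values of $v_\nu$ at the steps $t_j,\tau_x,\tau_x^{-1}$. The walk closes up if and only if the last $v_\nu$ is $1$ and
\begin{equation}\label{eq:close}
\prod_jw_j(t_j)\cdot\prod_xv_x(\tau_x)v_x'(\tau_x)^{-1}\cdot\prod_{\nu\text{ stay}}v_\nu(\alpha_\nu^\vee(z_\nu))=\text{a fixed element of }T.
\end{equation}
Let $D_\pi$ be the set of solutions $(t,\tau,z)$. Each up step adds a torsor under a line bundle, so $Y_\pi\to D_\pi$ is an affine fibration.

An element $u\in T^k$ sends $\eta_\nu$ to $u_1\eta_\nu u_{(\nu)}^{-1}$. Here $u_{(\nu)}=u_j$ at the corners of the $j$-th chain, and $u_{(\nu+1)}=\sigma(u_{(\nu)})$ at simple steps. So $u$ multiplies $\tau_x$ by the jump of $u_{(\nu)}$ at that step, and it multiplies the coordinate $z_\nu$ of a stay by $\alpha_\nu(u_{(\nu)})$. This proves (1). It also shows that $\lambda\in\ft^k$ is a rational cocharacter of $Z_\pi$ if and only if
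\begin{equation}\label{eq:stab}
v_\nu\lambda_{(\nu)}=\lambda_1\quad\text{for all }\nu.
\end{equation}

\emph{Images.} By \eqref{eq:close}, the orthogonal complement of the direction of $\chi(D_\pi)$ consists of the vectors $\lambda=(w_j^{-1}\mu)_j$, where $\mu\in\ft$ satisfies
$$v_x^{-1}\mu=v_x'^{-1}\mu\ \text{ for all }x,\qquad\alpha_\nu(v_\nu^{-1}\mu)=0\ \text{ for all stays }\nu.$$
The second condition says that $v_\nu^{-1}\mu$ changes by $\sigma$ at every simple step. The first says that it takes the same value at the two corners glued at the start of $x$. By the second, it then does so at the end of $x$ as well. Together they say that $v_\nu^{-1}\mu=\lambda_{(\nu)}$ for all $\nu$, which is \eqref{eq:stab}.

These $\mu$ form the fixed space of a subgroup of $W$, hence the cocharacter space of the centre of a Levi subgroup $L$. So $Z_\pi^\circ=Z_{L,w}$, and the closed set $\chi(D_\pi)$ has the dimension of $S_{L,w}$. The fixed locus of $Z_\pi^\circ$ in $Y_\pi$ surjects onto $D_\pi$, so $\chi(D_\pi)\subset S_{L,w}$. This proves (2).

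Finally, $Y_P$ is defined by the condition that $v_\nu\in W_L$ at all corners of the first chain. If $Z_\pi^\circ=Z_{L,w}$, this condition follows from \eqref{eq:stab}. This proves (3).
\end{proof}

The lattices in this construction do not depend on $p$. From now on we choose $m$ so that it kills the component groups of all $Z_\pi$ and of the kernels of all maps $D_\pi\to T^k$, for both $G$ and $G^\vee$.

\subsection{Perverse cohomology}
Fix $\bs\in T[m]^k$ and put
$$F^\bs=\chi_*\omega_{\Mc^\bs}\langle-d_\bs-kn\rangle,\qquad Q=\bigoplus_i{}^p\!H^i(F^\bs).$$
The ring $H_G=H^*(\mathrm{pt}/G)$ acts on $Q$. Up to a shift we may compute $F^\bs$ from $Y^\bs/T^k$.

The fixed locus $Y_\pi^\bs$ is empty unless $\bs\in Z_\pi$, and in that case it is an affine fibration over $D_\pi$. So its contribution to $F^\bs$ has cohomology sheaves which are sums of Kummer local systems on $\chi(Y_\pi)$, of order dividing $m$. Hence all simple constituents of $Q$ are such local systems on subtori $S_{L,w}$. In particular $F^\bs$ is lisse near a generic $t$. Base change for the costalk then gives
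\begin{equation}\label{eq:stalk}
H^*(F^\bs_t)=H^*(M_G^\bs)\langle d_\bs+kn\rangle.
\end{equation}

\begin{lemma}\label{lem:weyl}
Let $v\in W$ act on the first factor of $T^k$. Then $v_*F^\bs\cong F^{v\bs}$, compatibly with the action of $H_G$.
\end{lemma}
\begin{proof}
Put $J=G_{s_1}^\circ$. Conjugation by $\dot v$ reduces us to showing that $F^\bs$ does not change if, at the first boundary circle, we replace $B_{s_1}$ by another Borel subgroup of $J$ containing $T$. By base change, $B_{s_1}$ enters only through the direct image of $\omega$ along the Grothendieck--Springer map of adjoint quotients $B_{s_1}/B_{s_1}\to J/J\times T$. This map is proper, small and birational onto its image. So the direct image is a shifted intersection complex of the image, which does not depend on the Borel subgroup.
\end{proof}

\begin{proposition}\label{prop:perverse}
There is a canonical finite $H_G$-stable filtration $Q=Q^0\supset Q^1\supset\cdots$ such that
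$$Q^q/Q^{q+1}=\bigoplus_SQ_S[\dim S],$$
where $S$ runs through the subtori $S_{L,w}$ of codimension $q$ and $Q_S$ is a graded local system on $S$. Every nonzero element of a stalk of $Q_S$ generates an $H_G$-module of Krull dimension $q$.
\end{proposition}
\begin{proof}
Fix $S=S_{L,w}$ of codimension $q$. We claim that the largest subobject of $Q$ supported on $S$ contains all constituents with support $S$, and that its generic stalk has the stated property.

The claim implies the proposition. Indeed, let $Q^q$ be the sum of these subobjects over all $S$ of codimension at least $q$. The image in $Q^q/Q^{q+1}$ of the subobject for $S$ has only constituents with support $S$. So these images form a direct sum, and each is a shifted local system.

By Lemma \ref{lem:weyl} we may assume that $L$ is the Levi factor of some $P\supset B$. The claim can be checked on the open set $V\subset T^k$ obtained by removing all $S_{L',w'}$ which do not contain $S$. Write $Y_P$ as the union of the subsets $Y_{P,w'}$ on which $\xi_j\in P\dot w'_jU/U$. Projecting the relation to $L/[L,L]$ gives $\chi(Y_{P,w'})\subset S_{L,w'}$. So $Y_P=Y_{P,w}$ over $V$. By Proposition \ref{prop:cells}(3), this closed set is, over $V$, exactly the union of the cells with image $S$.

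The closed embedding of $Y_P^\bs$ now gives a triangle $F'\to F^\bs\to F''$ on $V$. All constituents of $F'$ have support $S$, and none of $F''$ do. So the long exact sequence of perverse cohomology breaks into short exact sequences, and ${}^p\!H^*(F')$ is the largest subobject of $Q$ supported on $S$. This proves the first half of the claim.

Up to a shift, the stalk of $F'$ at $t\in S\cap V$ is the $T^k$-equivariant Borel--Moore homology of the fibre of $Y_{P,w}^\bs$ over $t$. Let $Z=Z_{L,w}$, a torus of dimension $q$. Projection from $P$ to $L$ defines a map $Y_{P,w}\to Y^Z$ over $T^k$, and this is an equivariant affine fibration. To see it, use the relation to eliminate $c_1$. The assertion is clear for the free data $a_i,b_i$ and $(c_j,\xi_j)_{j\geq2}$. The remaining condition $c_1\in B$ depends only on their images in $L$, since $B$ contains the unipotent radical of $P$.

We may therefore replace the fibre by the fibre $X$ of $(Y^Z)^\bs$, shifting degrees on each component. By Proposition \ref{prop:cells}(2), the torus $T^k/Z$ acts on $X$ with finite stabilisers. So the $T^k/Z$-equivariant Borel--Moore homology of $X$ is finite dimensional, and the $T^k$-equivariant one has a finite filtration by shifted copies of $H^*(\mathrm{pt}/Z)$. This ring is a domain of dimension $q$. It is finite over $H_G$, because $Z$ embeds into the first factor of $T^k$. This proves the second half.
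\end{proof}

\subsection{Recovering the generic fibre}
Let $\Lambda=C(\widetilde T^k)$, an exterior algebra, and let $\Lc=\Ql\otimes_\Lambda(\Ql)_{\widetilde T^k}$. This is the cofree ind-unipotent local system, with stalk $\operatorname{Sym}H^1(\widetilde T^k)$. The polynomial ring $\operatorname{Ext}_\Lambda(\Ql,\Ql)=\operatorname{Sym}H_1(\widetilde T^k)$ acts on it by logarithms of monodromy. Let $\fm$ be the augmentation ideal of this ring. With $[m]:\widetilde T^k\to T^k$, put
\begin{equation}\label{eq:mellin}
\mathcal H^\bs=H^*\big(\widetilde T^k,[m]^*F^\bs\otimes\Lc\big)=H^*\big(\Ql\otimes_\Lambda R\Gamma(\widetilde T^k,[m]^*F^\bs)\big).
\end{equation}
The deck group $T[m]^k$ acts on $\mathcal H^\bs$.

The local system $Q_{T^k}$ extends \eqref{eq:stalk} to all of $T^k$. Its generalised monodromy eigenspaces are indexed by the characters $\bk$ of $T[m]^k$. They give a decomposition $H^*(M_G^\bs)=\bigoplus_{\bk}H^*(M_G^\bs)_{\bk}$.

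\begin{theorem}\label{thm:fibre}
For $a\gg0$ there is an isomorphism
$$\mathcal H^\bs/\fm^a\mathcal H^\bs\cong H^*(M_G^\bs)\langle d_\bs+kn\rangle$$
which respects degrees and weights. It takes the isotypic components of the deck group to the generalised eigenspaces.
\end{theorem}
\begin{proof}
Let $S$ have codimension $q$. On each component of $[m]^{-1}S$, the local system $[m]^*Q_S$ is unipotent. Its cohomology with coefficients in $\Lc$ is therefore concentrated in degree zero. There it is the tensor product of a stalk with $\operatorname{Sym}H^1(T^k/S)$, functorially in the local system. So the hypercohomology $N_q$ of $[m]^*(Q^q/Q^{q+1})\otimes\Lc$ lies in the single degree $q-kn$. It has two further properties.

(a) \emph{For $q<q'$, every $H_G$-linear map $N_q\to N_{q'}$ is zero.} Indeed, by Proposition \ref{prop:perverse}, nonzero cyclic submodules have dimension $q$ in the source and $q'$ in the target.

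(b) \emph{For $q>0$ we have $\fm N_q=N_q$.} Indeed, each graded piece of $N_q$ has a finite filtration by modules $\operatorname{Sym}H^1(T^k/S)$. On such a module, any vector not tangent to $S$ acts as a nonzero directional derivative, hence surjectively.

Apply (a) to the spectral sequence of the filtration $Q^\bullet$, whose differentials raise $q$. We get
$$H^{q-kn}(\widetilde T^k,[m]^*Q\otimes\Lc)=N_q.$$
These are the columns of the perverse spectral sequence converging to $\mathcal H^\bs$. Its differentials are again $H_G$-linear and raise $q$, so it degenerates. Hence $\mathcal H^\bs$ surjects onto $N_0$, and the kernel is filtered by the $N_q$ with $q>0$.

By (b) we obtain $\mathcal H^\bs/\fm^a\mathcal H^\bs=N_0/\fm^aN_0$. The space $N_0$ is a stalk of $Q_{T^k}$, so it is finite dimensional and killed by $\fm^a$ for large $a$. The deck group acts on it through the semisimple part of the monodromy. The weights of a mixed local system do not depend on the point, so \eqref{eq:stalk} finishes the proof.
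\end{proof}

\section{Character varieties and Langlands duality}
\subsection{Gluing}
Let $\bM$ be the stack of local systems on $\Sigma$ with values in $\bG$, together with a lift to $\bB$ along the boundary. Its points are $G$-local systems with an automorphism of order dividing $m$ and a compatible $\widetilde B_{s_j}$-structure on the $j$-th circle. So $\bM=\coprod_\bs\bM^\bs$, where $\bM^\bs$ is a $T[m]^k$-gerbe over $\Mc^\bs\times_{T^k}\widetilde T^k$. In particular, as $\Lambda$-modules,
\begin{equation}\label{eq:total}
R\Gamma(\widetilde T^k,[m]^*F^\bs)=\CBM(\bM^\bs)\langle-d_\bs-kn\rangle.
\end{equation}

Cut $\Sigma$ along $e$ arcs into a disc. The boundary of the disc consists of $2e$ \emph{sides}, two for each arc, alternating with $2e$ intervals of $\partial\Sigma$. A side carries a point of $\bH$, so gluing gives
$$\bM=X_2\times_{X_1}X_3,\qquad X_1=\bH^{2e},\quad X_2=\underbrace{\bB\times_\bG\cdots\times_\bG\bB}_{2e},\quad X_3=\bH^e.$$
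Here $f_2:X_2\to X_1$ takes cyclically consecutive pairs, and $f_3:X_3\to X_1$ places a pair and its reverse on the two sides of an arc.

The map $\bB\to\mathrm{pt}/\widetilde T$ gives compatible algebra maps $R_i\to C(X_i)$, where $R_1=R^{\otimes4e}$ and $R_2,R_3$ are two quotients of $R_1$ isomorphic to $R^{\otimes2e}$. By the Eilenberg--Moore theorem,
$$R_\partial:=R_2\otimes_{R_1}R_3=C\big((\widetilde T/\widetilde T)^k\big)$$
is the algebra of cochains on the stack of $\widetilde T$-local systems on $\partial\Sigma$. The algebra $\Lambda$ is free commutative on $H^1(R_\partial)$. So the action of $R_\partial$ on $\CBM(\bM)$ determines that of $\Lambda$.

Let $E\in\Pc$ be the sum of all simple objects, each shifted so that its bimodule starts in degree zero. Then $\Hyp(E)$ lies in even degrees. Put $A=\Hom(E,E)$.

\begin{proposition}\label{prop:glue}
There is an equivalence of $R_\partial$-modules
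$$\bigoplus_\bs\CBM(\bM^\bs)\langle-d_\bs-kn\rangle\cong\Big(\Hom(E*E,\one)^{\otimes e}\otimes_{A^{\otimes2e}}\Hom(\one,E^{*2e})\Big)\langle(e-1)n\rangle.$$
Here the copies of $A$ are indexed by the sides, and $R_3$ and $R_2$ act on the first and second factor. The right hand side splits according to one label $(s_j,\kappa_j)$ for each boundary circle. That summand is the $\bk$-isotypic part of the summand $\bs$ on the left.
\end{proposition}
\begin{proof}
The functor $\Pi=R\Gamma(X_2,f_2^!(-))$ from $\D(X_1)$ to $R_2$-modules is $R_1$-linear and preserves colimits. The object $E^{\boxtimes2e}$ is a compact generator of $\D(X_1)$ over $\Vc$, with endomorphism algebra $A^{\otimes2e}$. So evaluation is an $R_1$-linear equivalence of functors
$$\Hom(E^{\boxtimes2e},-)\otimes_{A^{\otimes2e}}\Pi(E^{\boxtimes2e})\xrightarrow{\ \sim\ }\Pi.$$
Apply this to the $R_3$-module $f_{3*}\omega$. By base change, the target becomes $\CBM(\bM)$ with its action of $R_2\otimes_{R_1}R_3$.

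We identify the two factors over the component of $s$ in $\bG$. Put $b=\dim B_s=N_s+n$. The $2e$-fold convolution is defined by a smooth pullback of relative dimension $(2e-1)b$ and a proper pushforward to $\bH$. The base change of that pushforward to the diagonal of $\bB$ has source $X_2$. Hence
$$\Pi(E^{\boxtimes2e})=\Hom(\one,E^{*2e})\langle2(2e-1)b\rangle.$$
Similarly, the restriction of $F*F'$ to the diagonal is the pushforward of $F\otimes\mathrm{rev}^*F'$ along $\bH\to\bB$, where $\mathrm{rev}$ reverses a pair. Since $\Ql=\omega_\bB\langle2b\rangle$, adjunction gives
$$\Hom(E^{\boxtimes2e},f_{3*}\omega)=\Hom(E*E,\one)^{\otimes e}\langle-2eb\rangle.$$
The total shift is $2(e-1)b=d_\bs+kn+(e-1)n$, as claimed.

The idempotents of $A$ split the tensor product according to a label at each end of each side. A summand vanishes unless the labels agree across every interval and every arc, that is, unless they are constant along each boundary circle. A deck transformation $z\in T[m]$ of the $j$-th circle changes the gluing isomorphism in $X_2\times_{X_1}X_3$ by $z$ at one end of one side. So it acts on this summand through $\kappa_j$.
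\end{proof}

\subsection{Mirror symmetry}
\begin{theorem}\label{thm:mirror}
For all $\bs\in T[m]^k$ and $\bk\in T^\vee[m]^k$, and all generic tuples for $G$ and $G^\vee$, there is an isomorphism respecting degrees and weights
$$H^*(M_G^\bs)_{\bk}\langle d_\bs\rangle\cong H^*(M_{G^\vee}^{\bk})_\bs\langle d_{\bk}\rangle.$$
\end{theorem}
\begin{proof}
The algebras $R_i$ are pure. By Theorem \ref{thm:LY}(1), so are $A$, $\Hom(E*E,\one)$ and $\Hom(\one,E^{*2e})$. Put $I=\Hyp(E)$. By Proposition \ref{prop:erw}, their cohomologies are the spaces of bimodule maps
$$\operatorname{End}(I),\qquad\Hom(I\otimes_\bR I,\bR),\qquad\Hom(\bR,I\otimes_\bR\cdots\otimes_\bR I).$$
By naturality, these identifications respect the actions of all copies of $A$. They then respect the actions of $R_2$ and $R_3$, which are quotients of $R_1$.

By Lemma \ref{lem:formal}, the $R_\partial$-module in Proposition \ref{prop:glue} and its decomposition by labels depend only on the bimodule $I$. This bimodule is the same for $G$ and $G^\vee$, with $s$ and $\kappa$ exchanged. By \eqref{eq:mellin} and \eqref{eq:total}, the $\bk$-part of $\mathcal H^\bs$ for $G$ is therefore isomorphic to the $\bs$-part of $\mathcal H^{\bk}$ for $G^\vee$. The isomorphism respects degrees, weights and the action of $\fm$. Now divide by $\fm^a$ and apply Theorem \ref{thm:fibre} to both groups.
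\end{proof}
For $\bs=1$ this expresses the ordinary cohomology of $M_G$ through the centralisers $G^\vee_\kappa$. It is a Betti analogue of Ng\^o's endoscopic decomposition \cite{Ngo}.

\begin{proof}[Proof of part (1) of the Theorem]
Over $\Fp$, sum Theorem \ref{thm:mirror} over all $\bs$ and $\bk$ and use \eqref{eq:orb}.

Over $\mathbb C$, spread out the two generic tuples over a finitely generated ring. At the closed points of a dense open subset of its spectrum the tuples remain generic. There, the dimensions of the Frobenius weight spaces of each sector are those given by Deligne's weight filtration. So the complex case follows.
\end{proof}
Proposition \ref{prop:cells} holds over $\mathbb C$ as well, and shows that the mixed Hodge structures are of Tate type. So the orbifold mixed Hodge polynomials of $M_G$ and $M_{G^\vee}$ agree.

\subsection{$K$-theory}
\begin{proposition}\label{prop:K}
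Over $\Fp$ we have $K_i(M_G)\otimes\Ql\cong\bigoplus_rH^{2r-i,\,r}_\orb(M_G)$.
\end{proposition}
\begin{proof}
Conjugating $c_1$ to $t_1$ presents $M_G$ as the quotient of a smooth variety by a torus, with finite stabilisers of order prime to $p$. For such a stack, localisation and Riemann--Roch \cite{Toe,VV} identify $K$-theory with the higher Chow groups of the inertia stack:
$$K_i(M_G)\otimes\Ql\cong\bigoplus_\bs\bigoplus_r\operatorname{CH}^r(M_G^\bs,i)\otimes\Ql.$$
By Proposition \ref{prop:cells}, an affine fibration over $M_G^\bs$ is stratified by affine fibrations over finite gerbes over tori. So the rational motive of $M_G^\bs$ is mixed Tate. Over a finite field, every such motive is a direct sum of shifted Tate twists, see \cite[Section 2.5]{Ebe}. Hence $\operatorname{CH}^r(M_G^\bs,i)\otimes\Ql$ is the part of weight $2r$ in $H^{2r-i}(M_G^\bs)$. The shifts in \eqref{eq:orb} are powers of $(1)[2]$, and these do not change $i$.
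\end{proof}

\begin{proof}[Proof of part (2) of the Theorem]
By Theorem \ref{thm:fibre}, the dimensions of the weight spaces over $\Fp$ do not depend on the generic tuple. Reducing one tuple defined over a number field, we see that for large $p$ they agree with those over $\mathbb C$. So Theorem \ref{thm:lefschetz} and \eqref{eq:orb} give
$$H^{i,r}_\orb(M_{G^\vee})\cong H^{i+d-2r,\,d-r}_\orb(M_{G^\vee}).$$
Composing with part (1) gives the top row of the diagram. Since $2(d-r)-(i+d-2r)=d-i$, Proposition \ref{prop:K} identifies the sum of the targets over all $r$ with $K_{d-i}(M_{G^\vee})\otimes\Ql$.
\end{proof}

\appendix
\section{Curious hard Lefschetz}
In this appendix we work over $\mathbb C$ and fix a generic $t$. We follow the strategy of Mellit \cite{Mel} for $\mathrm{GL}_N$, replacing his explicit computation of the symplectic form by a count of ranks. For the weights of transgressed classes compare \cite{Shende}.

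\begin{theorem}\label{thm:lefschetz}
Let $\varpi$ be the symplectic form of $M_G$. For all $\bs$ and $i\geq0$, the map
$$\varpi^i:\gr^W_{d_\bs-2i}H^*(M_G^\bs)\to\gr^W_{d_\bs+2i}H^{*+2i}(M_G^\bs)$$
is an isomorphism.
\end{theorem}
\begin{proof}
\emph{The form has logarithmic poles.} For a smooth stack $X$, let $\mathcal A(X)=R\Gamma(X,\Omega^{\geq2})$. Let $\mathcal A_{\log}(X)$ be its logarithmic version, which computes $F^2H^*(X)$, see \cite{Del}. The natural map $\mathcal A_{\log}\to\mathcal A$ is an equivalence for $\mathrm{pt}/G$ and $\mathrm{pt}/T$.

By \cite{Cal,Saf}, the form $\varpi$ is obtained from the class of the Killing form in $H^4\mathcal A(\mathrm{pt}/G)$. One pulls this class back to $\Sigma\times M_G$, integrates over $\Sigma$, and trivialises the boundary terms in $\mathcal A(\mathrm{pt}/T)$. Since $\Sigma$ enters only as a homotopy type, these steps use nothing but the functoriality of $\mathcal A$. They can therefore be carried out in $\mathcal A_{\log}$. So $\varpi$ has logarithmic poles, and so do its pullbacks to smooth varieties.

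\emph{A dimension count.} Put $s=s_1$. The stack $Y_t^\bs/T^k$ is an affine fibration of rank $N_s$ over $M_G^\bs$. Each of its cells is an affine fibration, of some rank $f$, over $D_{\pi,t}/T^k$. The latter is a finite gerbe over a disjoint union of tori. By \eqref{eq:close} these have dimension
$$d_\pi=(e-1-k)n+\#\{\text{stays}\}.$$
Call a simple step \emph{integral} if $\alpha_\nu(s_{(\nu)})=1$. Since $\bs\in Z_\pi$, all stays are integral and $v_\nu(s_{(\nu)})=s$ for all $\nu$. Let $l_x$ be the number of positive roots of $G_s$ made negative by $\bar x^{-1}$. Each of the two sides labelled by $x$ has $l_x$ integral steps, and
$$f=\#\{\text{integral ups}\}+\sum_x(N_s-l_x).$$
The number of positive roots of $G_s$ made negative by $v_\nu^{-1}$ starts and ends at zero. It changes exactly at the integral ups and downs, so these are equal in number. It follows that $2f+\#\{\text{stays}\}=2eN_s$, that is,
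\begin{equation}\label{eq:count}
d_\pi+2f=d_\bs+2N_s.
\end{equation}

\emph{Nondegeneracy on cells.} Take $\bs=1$. Logarithmic $2$-forms on a smooth variety are the same as classes in $F^2H^2$. So the restriction of $\varpi$ to a cell is pulled back from a form $\varpi_\pi$ on $D_{\pi,t}/T^k$ which is translation invariant on each component. On $Y_t/T^k$ the form $\varpi$ has rank $d$. By \eqref{eq:count} the cell has codimension $f-\dim U$. So $\varpi_\pi$ has rank at least $d-2(f-\dim U)=d_\pi$, and is nondegenerate.

\emph{Conclusion.} For arbitrary $\bs$, the restriction of $\varpi$ to a cell is pulled back from the same form $\varpi_\pi$. Hard Lefschetz holds in the exterior algebra of a symplectic vector space. So on the compactly supported cohomology of the cell, $\varpi^i$ is an isomorphism from weight $d_\pi+2f-2i$ to weight $d_\pi+2f+2i$. By \eqref{eq:count}, the middle weight is the same for all cells. Since $\gr^W$ is exact, the five lemma gives the same statement for $H^*_c(Y_t^\bs/T^k)=H_c^*(M_G^\bs)\langle-2N_s\rangle$. Poincar\'e duality finishes the proof.
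\end{proof}

\begin{thebibliography}{WWW}
\bibitem[BGS]{BGS} A.~Beilinson, V.~Ginzburg, W.~Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).
\bibitem[BGN]{BGN} D.~Ben-Zvi, S.~Gunningham, D.~Nadler, \emph{The character field theory and homology of character varieties}, Math. Res. Lett. 26 (2019).
\bibitem[BN]{BN} D.~Ben-Zvi, D.~Nadler, \emph{The character theory of a complex group}, arXiv:0904.1247.
\bibitem[Cal]{Cal} D.~Calaque, \emph{Lagrangian structures on mapping stacks and semi-classical TFTs}, Contemp. Math. 643 (2015).
\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).
\bibitem[Deo]{Deo} V.~Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).
\bibitem[Ebe]{Ebe} J.~N.~Eberhardt, \emph{$K$-motives and Koszul duality}, Bull. Lond. Math. Soc. 54 (2022).
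\bibitem[EE]{EE} J.~N.~Eberhardt, A.~Eteve, \emph{Universal Koszul duality for Kac--Moody groups}, arXiv:2408.14716.
\bibitem[GO]{GO} P.~Gothen, A.~Oliveira, \emph{Topological mirror symmetry for parabolic Higgs bundles}, J. Geom. Phys. 137 (2019).
\bibitem[GWZ1]{GWZ1} M.~Groechenig, D.~Wyss, P.~Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. 221 (2020).
\bibitem[GWZ2]{GWZ2} M.~Groechenig, D.~Wyss, P.~Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. 33 (2020).
\bibitem[Hau]{Hau} T.~Hausel, \emph{Mirror symmetry and Langlands duality in the non-abelian Hodge theory of a curve}, Progr. Math. 235 (2005).
\bibitem[HT1]{HT1} T.~Hausel, M.~Thaddeus, \emph{Examples of mirror partners arising from integrable systems}, C. R. Acad. Sci. Paris 333 (2001).
\bibitem[HT2]{HT2} T.~Hausel, M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003).
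\bibitem[HL]{HL} Q.~P.~Ho, P.~Li, \emph{Revisiting mixed geometry}, arXiv:2202.04833.
\bibitem[LY]{LY} G.~Lusztig, Z.~Yun, \emph{Endoscopy for Hecke categories, character sheaves and representations}, Forum Math. Pi 8 (2020).
\bibitem[MS]{MS} D.~Maulik, J.~Shen, \emph{Endoscopic decompositions and the Hausel--Thaddeus conjecture}, Forum Math. Pi 9 (2021).
\bibitem[Mel]{Mel} A.~Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.
\bibitem[Ng\^o]{Ngo} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Saf]{Saf} P.~Safronov, \emph{Quasi-Hamiltonian reduction via classical Chern--Simons theory}, Adv. Math. 287 (2016).
\bibitem[She]{She} S.~Shen, \emph{Mirror symmetry for parabolic Higgs bundles via $p$-adic integration}, Adv. Math. (2024).
\bibitem[Shd]{Shende} V.~Shende, \emph{The weights of the tautological classes of character varieties}, arXiv:1411.4975.
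\bibitem[Soe]{Soe} W.~Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Su]{Su} T.~Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.
\bibitem[To\"e]{Toe} B.~To\"en, \emph{Th\'eor\`emes de Riemann--Roch pour les champs de Deligne--Mumford}, $K$-Theory 18 (1999).
\bibitem[VV]{VV} G.~Vezzosi, A.~Vistoli, \emph{Higher algebraic $K$-theory of group actions with finite stabilizers}, Duke Math. J. 113 (2002).
\bibitem[WWW]{WWW} B.~Wang, X.~Wen, Y.~Wen, \emph{Springer correspondence and mirror symmetries for parabolic Hitchin systems}, preprint (2024).
\end{thebibliography}
\end{document}
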